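\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\DeclareMathOperator{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\e}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{The discretization modulus of Hilbert space has order $n^{-3/2}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Bourgain's discretization modulus for embeddings of $n$-dimensional normed spaces into $L_p$, $2\le p<\infty$, has order $n^{-3/2}$. For $p=2$ this answers a question of Giladi, Naor and Schechtman. For $L_1$ we improve their lower bound from $n^{-5/2}$ to $n^{-2}$.
\end{abstract}

\section{Introduction}

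Recall that the \emph{distortion} $c_Y(M)$ of a metric space $(M,d_M)$ in a real Banach space $Y$ is the infimum of the numbers $D\ge 1$ for which some $f:M\to Y$ satisfies
\begin{equation}\label{eq:distortion}
\frac{d_M(x,y)}{D}\le \|f(x)-f(y)\|_Y\le d_M(x,y)\qquad (x,y\in M).
\end{equation}
We write $L_p=L_p[0,1]$, $L_p(Y)=L_p([0,1];Y)$ and $c_p(M)=c_{L_p}(M)$. Let $X$ be an $n$-dimensional normed space with unit ball $B_X$. By differentiation (see~\cite{BL}), linear maps suffice for computing $c_p(X)$ when $1<p<\infty$, and $c_2(X)\le\sqrt n$ by John's theorem~\cite{John}. A \emph{$\delta$-net} in $B_X$ is a maximal $\delta$-separated subset of $B_X$.

In his quantitative approach to Ribe's theorem~\cite{Ribe}, Bourgain~\cite{Bou} estimated how fine a net must be in order to detect the distortion of the whole space. The following formulation is from~\cite{GNS}.

\begin{definition}[Discretization modulus]
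For $\e\in(0,1)$, the modulus $\delta_{X\hookrightarrow Y}(\e)$ is the supremum of the numbers $\delta\in(0,1)$ such that $c_Y(\N)\ge(1-\e)c_Y(X)$ for all $\delta$-nets $\N$ in $B_X$. Its infimum over all $n$-dimensional spaces $X$ is denoted $\delta_n(Y,\e)$, and $\delta_n(Y)=\delta_n(Y,1/2)$.
\end{definition}

Bourgain's discretization theorem~\cite{Bou,GNS} gives $\delta_n(Y,\e)\ge \exp(-(n/\e)^{Cn})$ for every infinite dimensional $Y$ and $n\ge2$. Giladi, Naor and Schechtman~\cite{GNS}, building on work of Johnson, Maurey and Schechtman~\cite{JMS}, showed that much coarser nets suffice if the target may be enlarged to $L_p(Y)$. Namely, $c_Y(\N)\ge (1-\e)c_{L_p(Y)}(X)$ whenever $\delta\le c\e^2/(n^2c_Y(\N))$. (See~\cite{OR} for a study of the targets to which this method applies.) They deduced that $\delta_n(L_p)\ge cn^{-5/2}$ for all $p\in[1,\infty)$. Together with the example $X=\ell_1^n$ this gave
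\begin{equation}\label{eq:old}
\frac{c}{n^{5/2}}\le \delta_n(L_2)\le \frac{C}{n},
\end{equation}
and they asked for the asymptotic behavior of $\delta_n(L_2)$~\cite[Section~1]{GNS}. As far as we know, neither bound in~\eqref{eq:old} has been improved. We answer their question by improving both.

\begin{theorem}\label{thm:main}
Let $p\in[2,\infty)$. Then $\delta_n(L_p)$ has order $n^{-3/2}$. More precisely, there is a universal constant $C$ such that for all $n\in\mathbb N$ and $\e\in(0,1)$,
$$
\frac{\e^2}{C\sqrt p}\cdot\frac1{n^{3/2}}\le \delta_n(L_p,\e)\le \frac{Cp^5}{(1-\e)^9}\cdot\frac1{n^{3/2}}.
$$
\end{theorem}

The lower bound is a special case of an estimate for arbitrary targets. For $q\in[1,2]$, the Rademacher type $q$ constant $T_q(Y)$ is the least $T\in[1,\infty]$ such that $\E\|\sum_j\sigma_jy_j\|_Y^q\le T^q\sum_j\|y_j\|_Y^q$ for all finite sequences in $Y$. Here and below the $\sigma_j$ are independent uniform signs. Note that $T_1(Y)=1$ for every $Y$.

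\begin{theorem}\label{thm:type}
Let $X$ be an $n$-dimensional normed space, and let $Y\neq\{0\}$ be a Banach space with $T_q(Y)<\infty$, where $q\in[1,2]$. Suppose that $\e\in(0,1)$ and
\begin{equation}\label{eq:delta}
0<\delta\le \frac{10^{-4}\e^2}{T_q(Y)\,n^{\frac12+\frac1q}\,c_2(X)}.
\end{equation}
Then $c_Y(\N)\ge(1-\e)c_{L_p(Y)}(X)$ for every $\delta$-net $\N$ in $B_X$ and every $p\in[1,\infty)$.
\end{theorem}

In particular $\delta\le10^{-4}\e^2/n^2$ always suffices, and $\delta_n(L_1)\ge c/n^2$.

The proofs use the two devices with which Mendel and Naor~\cite{MN} related scaled Enflo type to Rademacher type. The first is smoothing and approximation: a map is averaged over a box of intermediate size, a linear argument is applied to the average, and the resulting error is absorbed by much longer increments. We average over the image of a box with $O(n)$ sides, and bound the error by the theorem of Ivanisvili, van Handel and Volberg~\cite{IHV} on Enflo type. The second device is to wind each coordinate around a circle, which we use in the example that proves sharpness. Our Lipschitz estimate for the average is a variant of a lemma of Begun~\cite{Beg}, and the idea of regarding the derivative as an operator into $L_p(Y)$ comes from~\cite{JMS,GNS}. In our argument this operator need not be an embedding. Its defect is bounded by a small multiple of a Euclidean norm, and we repair it by adding a Euclidean summand.

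\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:type}}

We begin with the example. Fix $p\in[2,\infty)$ and put $N=\lceil n^{p/2}\rceil$. There is an $N\times n$ matrix $A$ with entries $\pm n^{-1/2}$ such that
\begin{equation}\label{eq:A}
\|A\xi\|_p\le\Lambda\|\xi\|_2\qquad(\xi\in\R^n),
\end{equation}
where $\Lambda=C_0\sqrt p$ and $C_0\ge1$ is universal. This is classical~\cite{BDGJN}. Indeed, by Chevet's inequality (see~\cite[Chapter~3]{LT}), a standard Gaussian $N\times n$ matrix has expected $\ell_2^n\to\ell_p^N$ norm $O(\sqrt n+\sqrt pN^{1/p})$, and by Jensen's inequality the same holds for a matrix of random signs.

\begin{lemma}\label{lem:example}
Suppose that $K\ge1$ and $\Lambda K^2\le d\le\sqrt n$. There is an $n$-dimensional normed space $X$ with $c_2(X)\le d$ and $c_p(X)\ge d/\Lambda$ such that, for
$$
\delta\ge\delta_0:=\frac{96\Lambda K^9}{nd},
$$
every $\delta$-separated set $\N\subseteq B_X$ satisfies $c_p(\N)\le16d/K$.
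\end{lemma}

\begin{proof}
Define two norms on $\R^n$ by
$$
\|x\|_0=\min\left\{\|u\|_2+\frac{\|v\|_1}{d}:\ x=u+v\right\},\qquad
\|x\|_X=\max\left\{\|x\|_0,\ \frac Kd\|x\|_2,\ K\|Ax\|_\infty\right\}.
$$
The rows $a_1,\ldots,a_N$ of $A$ are Euclidean unit vectors. Hence $\frac Kd\|x\|_2\le\|x\|_X\le K\|x\|_2$, and $c_2(X)\le d$. We have $\|a_i\|_X=K$. Since $d\le\sqrt n$, the coordinate vectors satisfy $\|e_j\|_X=K/d$, and
\begin{equation}\label{eq:l1}
\|x\|_1\le\sqrt n\,\|x\|_0\le\sqrt n\qquad(x\in B_X).
\end{equation}
If $T:X\to L_p$ is linear and $\|T\|\le1$, then~\eqref{eq:A} and the triangle inequality in $L_{p/2}$ give
$$
\sum_{i=1}^N\|Ta_i\|_p^p\le\Lambda^p\int_0^1\Big(\sum_{j=1}^n|Te_j|^2\Big)^{p/2}
\le\Lambda^p\Big(\sum_{j=1}^n\|Te_j\|_p^2\Big)^{p/2}\le N\left(\frac{\Lambda K}{d}\right)^p.
$$
Thus $\|Ta_i\|_p\le\frac\Lambda d\|a_i\|_X$ for some $i$, which shows that $c_p(X)\ge d/\Lambda$.

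To embed $\N$, set
$$
b=\frac{8K^2}{\sqrt n},\qquad \ell=\frac{3\Lambda K^3}{\sqrt n},\qquad h=\frac{16K^2\ell}{\sqrt n}=\frac{48\Lambda K^5}{n},
$$
so that $\delta_0=2K^4h/d$. For $r>0$ let $\chi_r(s)=\max\{-r,\min\{s,r\}\}$, and apply this function to vectors coordinatewise. Put $g(x)=A\chi_b(x)$ and
$$
\Phi_1(x)=\frac Kd\,x,\qquad
\Phi_2(x)=\frac{K^2}{d}\left(he^{\mathrm{i}x_j/h}\right)_{j=1}^n,\qquad
\Phi_3(x)=\frac{K^2}{d}\big(g(x)-\chi_\ell(g(x))\big).
$$
The map $\Phi=(\Phi_1,\Phi_2,\Phi_3)$ takes values in $\ell_2^n\oplus_p\ell_2^{2n}\oplus_p\ell_p^N$, which embeds isometrically into $L_p$. The increments on which $\Phi_1$ is too small will be detected by $\Phi_2$ if they are short, and by $\Phi_3$ if they are long. Throughout, $x,y\in B_X$ and $z=x-y$.

\medskip\noindent\emph{The upper estimate.}
Write $z=u+v$ with $\|u\|_2+\|v\|_1/d=\|z\|_0$. The map $\Phi_1$ is $1$-Lipschitz on $X$. Since
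$$
h|e^{\mathrm{i}z_j/h}-1|\le\min\{|z_j|,2h\}\le|u_j|+\sqrt{2h|v_j|},
$$
we have
\begin{equation}\label{eq:phi2}
\|\Phi_2(x)-\Phi_2(y)\|_2\le\frac{K^2}{d}\left(\|u\|_2+\sqrt{2h\|v\|_1}\right)\le\|z\|_X+\sqrt{\delta_0\|z\|_X}.
\end{equation}

By~\eqref{eq:l1}, $\|\chi_b(x)\|_2^2\le b\|x\|_1\le8K^2$, and so $\|g(x)\|_p\le3\Lambda K$. The set $I=\{i:|g(x)_i|\ge\ell\}$ therefore satisfies
$$
|I|^{1/p}\le \frac{3\Lambda K}{\ell}=\frac{\sqrt n}{K^2}.
$$
If $y$ is close enough to $x$, then both $\Phi_3(x)$ and $\Phi_3(y)$ are supported on $I$. Moreover, $g(x)-g(y)=A\Delta z$ for a diagonal matrix $\Delta$ with entries in $[0,1]$, and $s\mapsto s-\chi_\ell(s)$ is $1$-Lipschitz. For such $y$ we get
$$
\|\Phi_3(x)-\Phi_3(y)\|_p\le\frac{K^2}{d}\left(\|A\Delta u\|_p+|I|^{1/p}\|A\Delta v\|_\infty\right)
\le\frac{\Lambda K^2}{d}\|u\|_2+\frac{\|v\|_1}{d}\le\|z\|_X.
$$
This holds near every point $x$ of the convex set $B_X$, so $\Phi_3$ is $1$-Lipschitz on $B_X$. Together with~\eqref{eq:phi2}, this gives
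\begin{equation}\label{eq:upper}
\|\Phi(x)-\Phi(y)\|\le4\|z\|_X\qquad\text{whenever }\|z\|_X\ge\delta_0.
\end{equation}

\medskip\noindent\emph{The lower estimate.}
We claim that for all $x,y\in B_X$,
\begin{equation}\label{eq:lower}
\|\Phi(x)-\Phi(y)\|\ge\frac{K}{4d}\|z\|_X.
\end{equation}
If $\|z\|_X\le\|z\|_2$, then $\Phi_1$ alone gives~\eqref{eq:lower}. Otherwise the maximum defining $\|z\|_X$ is attained by its third term. Writing $t=\|Az\|_\infty$, we then have $\|z\|_2<\|z\|_X=Kt$ and $\|z\|_1\ge t\sqrt n$. By Cauchy--Schwarz, for $J\subseteq\{1,\ldots,n\}$,
\begin{equation}\label{eq:small set}
|J|\le\frac{n}{4K^2}\quad\Longrightarrow\quad\frac1{\sqrt n}\sum_{j\in J}|z_j|\le\frac t2.
\end{equation}

Suppose that $t\le8\ell$, and let $J=\{j:|z_j|>h\}$. Then $|J|\le K^2t^2/h^2\le n/(4K^2)$. For $j\notin J$ we have $h|e^{\mathrm{i}z_j/h}-1|\ge|z_j|/2$. Hence, by~\eqref{eq:small set},
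$$
\|\Phi_2(x)-\Phi_2(y)\|_2\ge\frac{K^2}{2d}\Big(\sum_{j\notin J}z_j^2\Big)^{1/2}\ge\frac{K^2}{2d\sqrt n}\sum_{j\notin J}|z_j|\ge\frac{K^2t}{4d}.
$$

Suppose that $t>8\ell$, and let $J=\{j:\max\{|x_j|,|y_j|\}>b\}$. By~\eqref{eq:l1}, $|J|\le2\sqrt n/b=n/(4K^2)$. The vector $z'=\chi_b(x)-\chi_b(y)$ agrees with $z$ outside $J$, and $|z_j-z_j'|\le|z_j|$ for every $j$. Hence~\eqref{eq:small set} gives $\|g(x)-g(y)\|_\infty=\|Az'\|_\infty\ge t/2$, and
$$
\|\Phi_3(x)-\Phi_3(y)\|_p\ge\frac{K^2}{d}\left(\frac t2-2\ell\right)\ge\frac{K^2t}{4d}.
$$
This proves~\eqref{eq:lower}. The lemma follows from~\eqref{eq:upper} and~\eqref{eq:lower}.
\end{proof}

We turn to Theorem~\ref{thm:type}. From now on $X$ is an arbitrary $n$-dimensional normed space. The next lemma selects the sides of the box. It is a standard consequence of the sparsification of John's decomposition (compare~\cite{Sri}).

\begin{lemma}\label{lem:factor}
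There are $m\le13n$ and linear maps $U:\R^m\to X$ and $V:X\to\R^m$ such that for all $x\in X$ and $w\in\R^m$,
$$
UVx=x,\qquad\|Uw\|_X\le\|w\|_1,\qquad\|Vx\|_2\le\|x\|_X.
$$
\end{lemma}

\begin{proof}
Identify $X$ with $\R^n$ so that the Euclidean ball is the ellipsoid of least volume containing $B_X$. By John's theorem, $\mathrm{Id}=\sum_j\gamma_ju_j\otimes u_j$, where $\gamma_j>0$ and $\|u_j\|_X=\|u_j\|_2=1$. The theorem of Batson, Spielman and Srivastava~\cite[Theorem~3.1]{BSS} states that the weights in such a decomposition can be replaced by weights $t_j\ge0$, at most $4n$ of them nonzero, so that $Q=\sum_jt_ju_j\otimes u_j$ satisfies $\mathrm{Id}\preceq Q\preceq9\,\mathrm{Id}$.

Taking traces gives $\sum_jt_j\le9n$. After splitting each nonzero summand into $\lceil t_j\rceil$ equal parts, we may assume that there are $m\le13n$ summands and that $t_j\le1$ for all $j$. Put $Ue_j=\sqrt{t_j}\,u_j$ and $V=U^*Q^{-1}$. Then $\|Ue_j\|_X\le1$ and $UU^*=Q$. Consequently $UV=\mathrm{Id}$ and $\|Vx\|_2^2=\langle Q^{-1}x,x\rangle\le\|x\|_2^2\le\|x\|_X^2$.
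\end{proof}

For $k\in\mathbb N$ and $r>0$, let $\mu_r^k$ be the probability measure on $\R^k$ with density
$$
\rho(w)=\mathbf 1_{[-r,r]^k}(w)\prod_{j=1}^k\frac1r\cos^2\left(\frac{\pi w_j}{2r}\right).
$$
In every direction this measure is a mixture of segments whose average Euclidean length is at least $2r/\pi$, whatever the dimension. We will use this twice, in the following form.

\begin{lemma}\label{lem:chords}
For every $\lambda\in\R^k\setminus\{0\}$ there is a Borel measure $\kappa$ on the set of pairs $(w,t)\in\R^k\times(0,\infty)$ with $w,w+t\lambda\in[-r,r]^k$ that has the following properties. Its total mass is at most $\pi\|\lambda\|_2/(2r)$, and for every bounded Borel function $\varphi$ on $[-r,r]^k$,
\begin{equation}\label{eq:chords}
\int\varphi\,d\mu_r^k=\int\!\!\int_0^t\varphi(w+\tau\lambda)\,d\tau\,d\kappa(w,t).
\end{equation}
In particular, $\int t\,d\kappa(w,t)=1$.
\end{lemma}

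\begin{proof}
The density $\rho$ is log-concave and continuously differentiable. Thus for $y\in\lambda^\perp$ and $s>0$, the set $\{\tau:\rho(y+\tau\lambda)>s\}$ is either empty or a bounded interval $(\alpha,\beta)$. Restrict the measure $\|\lambda\|_2\,dy\,ds$ to the pairs for which this set is nonempty, and let $\kappa$ be its image under $(y,s)\mapsto(y+\alpha\lambda,\beta-\alpha)$. Fubini's theorem gives~\eqref{eq:chords}. Since $\rho$ is unimodal on every line, the total mass of $\kappa$ is
$$
\|\lambda\|_2\int_{\lambda^\perp}\max_\tau\rho(y+\tau\lambda)\,dy=\frac12\int_{\R^k}|\partial_\lambda\rho(w)|\,dw
=\frac\pi{2r}\int\Big|\sum_{j=1}^k\lambda_j\tan\left(\frac{\pi w_j}{2r}\right)\Big|\,d\mu_r^k(w).
$$
Under $\mu_r^k$ the variables $\tan(\pi w_j/(2r))$ are independent and symmetric, with second moment $1$. The last integral is therefore at most $\|\lambda\|_2$.
\end{proof}

Let $Y,q,\e,\delta,\N$ be as in Theorem~\ref{thm:type}. Fix $D>c_Y(\N)$ and a map $f:\N\to Y$ satisfying~\eqref{eq:distortion}. Extend $f$ to $B_X$ by composing it with a Borel choice of a nearest point of $\N$. The extension has finite range, so all the vector-valued integrals and derivatives below are taken in a finite dimensional subspace of $Y$. It satisfies
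\begin{equation}\label{eq:coarse}
\frac{\|x-y\|_X}{D}-2\delta\le\|f(x)-f(y)\|_Y\le\|x-y\|_X+2\delta\qquad(x,y\in B_X).
\end{equation}
Put $\eta=\e/2$ and $s=\pi\delta/\eta$, and take $m,U,V$ from Lemma~\ref{lem:factor}. By~\eqref{eq:delta} we have $ms\le1/2$, so $U([-s,s]^m)\subseteq\frac12B_X$. Define $F:\frac12B_X\to Y$ by
$$
F(x)=\int f(x+Uw)\,d\mu_s^m(w).
$$

\begin{lemma}\label{lem:smooth}
Let $\theta=750\,T_q(Y)n^{1/q}\delta/\eta$. For all $x,y\in\frac12B_X$,
$$
\frac{\|x-y\|_X}{D}-\theta\le\|F(x)-F(y)\|_Y\le(1+\eta)\|x-y\|_X.
$$
\end{lemma}

\begin{proof}
Assume that $z=y-x\neq0$, and apply Lemma~\ref{lem:chords} to $\mu_s^m$ and $\lambda=Vz$. Then $U\lambda=z$, and $\kappa$ has mass at most $\pi\|z\|_X/(2s)$. For $(w,t)$ as in that lemma, the function $\psi_w(\tau)=f(x+Uw+\tau z)$ is defined on $[0,t+1]$, because $x+Uw$ and $y+U(w+t\lambda)$ lie in $B_X$. By~\eqref{eq:chords},
$$
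F(y)-F(x)=\int\!\!\int_0^t\big(\psi_w(\tau+1)-\psi_w(\tau)\big)\,d\tau\,d\kappa
=\int\!\!\int_0^1\big(\psi_w(\tau+t)-\psi_w(\tau)\big)\,d\tau\,d\kappa.
$$
Hence~\eqref{eq:coarse} gives
$$
\|F(y)-F(x)\|_Y\le\int\big(t\|z\|_X+2\delta\big)\,d\kappa\le\left(1+\frac{\pi\delta}{s}\right)\|z\|_X=(1+\eta)\|z\|_X.
$$

For the lower bound we use the theorem of~\cite{IHV}, according to which every $G:\{-1,1\}^m\to Y$ satisfies
\begin{equation}\label{eq:enflo}
\E\|G(\sigma)-G(-\sigma)\|_Y^q\le\left(\frac{\pi}{\sqrt2}T_q(Y)\right)^q\sum_{j=1}^m\E\|G(\sigma)-G(\sigma-2\sigma_je_j)\|_Y^q.
\end{equation}
Let $w,w'$ be independent with law $\mu_s^m$. For $\sigma\in\{-1,1\}^m$, let the $j$th coordinate of $w^\sigma$ be $w_j$ if $\sigma_j=1$, and $w_j'$ otherwise. For each $\sigma$ the pair $(w^\sigma,w^{-\sigma})$ has the same law as $(w,w')$. Changing one sign changes $G(\sigma)=f(x+Uw^\sigma)$ by at most $2s+2\delta\le3s$. Applying~\eqref{eq:enflo} for fixed $w,w'$ and then integrating, we obtain
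\begin{align*}
\int\|f(x+Uw)-F(x)\|_Y\,d\mu_s^m(w)&\le\E\|f(x+Uw)-f(x+Uw')\|_Y\\
&\le9T_q(Y)m^{1/q}s\le117\,T_q(Y)n^{1/q}s.
\end{align*}
The same bound holds at $y$. Therefore
\begin{align*}
\|F(x)-F(y)\|_Y&\ge\int\|f(x+Uw)-f(y+Uw)\|_Y\,d\mu_s^m(w)-234\,T_q(Y)n^{1/q}s\\
&\ge\frac{\|x-y\|_X}{D}-235\,T_q(Y)n^{1/q}s,
\end{align*}
where we used~\eqref{eq:coarse} and $2\delta\le s$. Since $235\pi<750$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Write $d=c_2(X)$, and choose a linear map $S:X\to\R^n$ with $\|Sx\|_2\le\|x\|_X\le d\|Sx\|_2$. Put $r=1/(2d\sqrt n)$, so that $S^{-1}([-r,r]^n)\subseteq\frac12B_X$. Let $\nu$ be the image of $\mu_r^n$ under $S^{-1}$. By Lemma~\ref{lem:smooth} and Rademacher's theorem, $F$ is differentiable $\nu$-almost everywhere. The formula $(Ra)(x)=F'(x)a$ thus defines a linear map $R:X\to L_\infty(\nu;Y)$ with $\|R\|\le1+\eta$.

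Fix $a\in X\setminus\{0\}$, and apply Lemma~\ref{lem:chords} to $\mu_r^n$ and $\lambda=Sa$. Let $\varphi(w)=\|\partial_aF(S^{-1}w)\|_Y$ if this directional derivative exists, and $\varphi(w)=0$ otherwise. The restriction of $F$ to any segment is Lipschitz. Hence, for every pair $(w,t)$ as in Lemma~\ref{lem:chords},
$$
\int_0^t\varphi(w+\tau\lambda)\,d\tau\ge\|F(S^{-1}w+ta)-F(S^{-1}w)\|_Y\ge\frac{t\|a\|_X}{D}-\theta.
$$
Integration with respect to $\kappa$ gives
\begin{equation}\label{eq:defect}
\|Ra\|_{L_1(\nu;Y)}\ge\frac{\|a\|_X}{D}-\pi d\sqrt n\,\theta\,\|Sa\|_2\ge\frac{\|a\|_X}{D}-\eta\|Sa\|_2.
\end{equation}
The last step holds because~\eqref{eq:delta} implies $\pi d\sqrt n\,\theta\le750\pi\cdot4\cdot10^{-4}\eta<\eta$.

Let $\Gamma:\ell_2^n\to L_p(Y)$ be a linear isometric embedding, obtained by multiplying normalized Gaussian variables by a unit vector of $Y$. Define
$$
Ta=\big(Ra,\ \eta^{1/p}\,\Gamma Sa\big)\in L_p(\nu;Y)\oplus_pL_p(Y).
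$$
The space on the right is isometric to $L_p(Y)$. We have
$$
\|Ta\|^p=\|Ra\|_{L_p(\nu;Y)}^p+\eta\|Sa\|_2^p\le(1+\eta)^{p+1}\|a\|_X^p,
$$
while~\eqref{eq:defect} and H\"older's inequality give
$$
\frac{\|a\|_X}{D}\le\|Ra\|_{L_p(\nu;Y)}+\eta\|Sa\|_2\le(1+\eta)^{1-1/p}\|Ta\|.
$$
Hence $c_{L_p(Y)}(X)\le(1+\eta)^2D\le D/(1-\e)$. It remains to let $D$ decrease to $c_Y(\N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The space $L_p(L_p)$ is isometric to $L_p$, and $T_2(L_p)\le\sqrt p$ by Khintchine's inequality. Theorem~\ref{thm:type} with $q=2$ therefore gives
\begin{equation}\label{eq:two parameters}
\delta_{X\hookrightarrow L_p}(\e)\ge\frac{10^{-4}\e^2}{\sqrt p\;n\,c_2(X)}
\end{equation}
for every $n$-dimensional $X$. Since $c_2(X)\le\sqrt n$, the lower bound follows.

For the upper bound put $K=17\Lambda/(1-\e)$. If $\sqrt n\ge\Lambda K^2$, let $X$ be the space of Lemma~\ref{lem:example} with $d=\sqrt n$. For every $\delta\ge\delta_0$, each $\delta$-net $\N$ in $B_X$ satisfies
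$$
c_p(\N)\le \frac{16d}{K}<(1-\e)\frac d\Lambda\le(1-\e)c_p(X).
$$
Thus $\delta_n(L_p,\e)\le96\Lambda K^9n^{-3/2}$. If $\sqrt n<\Lambda K^2$, the same inequality holds because its right-hand side exceeds $1$. Finally, $\Lambda K^9=17^9C_0^{10}p^5(1-\e)^{-9}$.
\end{proof}

\begin{remark}
The estimate~\eqref{eq:two parameters} is sharp in $n$ and $c_2(X)$ simultaneously. Fix $p\in[2,\infty)$ and $\e\in(0,1)$, and let $K$ be as in the last proof. Lemma~\ref{lem:example} applies to every $d\in[\Lambda K^2,\sqrt n]$. Throughout this range, the infimum of $\delta_{X\hookrightarrow L_p}(\e)$ over the $n$-dimensional spaces with $c_2(X)\le d$ therefore has order $1/(nd)$, with constants depending only on $p$ and $\e$.
\end{remark}

\begin{remark}
For $1\le p<2$ we have $T_p(L_p)=1$, so Theorem~\ref{thm:type} gives
$$
\delta_n(L_p,\e)\ge\frac{10^{-4}\e^2}{n^{1+1/p}}.
$$
This improves the exponent $5/2$ of~\cite{GNS} for every such $p$. However, Lemma~\ref{lem:example} requires $p\ge2$, and we do not know whether the exponent $1+1/p$ is optimal. In particular, the exact order of $\delta_n(L_1)$, which is also asked for in~\cite{GNS}, is not determined here.
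\end{remark}

\end{document}
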